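\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.2cm,vmargin=3.2cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{oss}{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\Cmax}{|\mathcal{C}_{\max}|}

\title{The probability of unusually large components for percolation on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a graph on $n$ vertices whose edges are retained independently, with arbitrary probabilities. Let $\Cmax$ be the size of the largest component, and let $\|\tau\|_q$ be the $L^q$ norm of the two-point function with respect to a uniform pair of vertices. We show that there is a universal constant $C$ such that, for all $q\ge 3/2$ and $A\ge1$,
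\[\P\big(\Cmax\ge CqA\,n\|\tau\|_q^{1/2}\big)\le e^{-A^{2q}}.\]
The exponent $2q$ is optimal, whereas for $1\le q<3/2$ the optimal exponent is $2$. The cubic tail of critical random graphs is thus the endpoint case of an inequality valid on every graph. When $\|\tau\|_q$ is comparable to $\|\tau\|_1$, the scale $n\|\tau\|_q^{1/2}$ is the typical size of the largest component, and the bound improves on the exponential tail of Hutchcroft. The main step is a reverse tree-graph inequality. It also shows, given recent two-point estimates, that Gladkov's three-point inequality is sharp up to a constant for critical percolation on $\Z^3$.
\vskip0.3cm
\textbf{Keywords}: Percolation, component size, two-point function, tree-graph inequality, exploration process
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite graph without loops, and declare each edge $e$ open with probability $p_e\in[0,1]$, independently of the others. Fix a set $\Lambda\subseteq V$ of $n\ge1$ vertices. By the \emph{size} of an open component we mean the number of vertices of $\Lambda$ that it contains; on a first reading one may take $\Lambda=V$. We write $|\CC(x)|$ for the size of the component of $x$, $\Cmax$ for the largest size, and $V_n$ for a uniformly chosen vertex of $\Lambda$.

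In the critical Erd\H{o}s--R\'enyi graph, the probability that $\Cmax$ exceeds $An^{2/3}$ is of order $A^{-3/2}e^{-A^3/8}$, by a theorem of Pittel \cite{Pi}. For critical percolation on a random $d$-regular graph, Nachmias and Peres \cite{NP} proved an upper bound with a cubic exponent, and De Ambroggio and Roberts \cite{DR2} found the exact order
\[A^{-3/2}\exp\Big(-\frac{(d-1)(d-2)}{8d^2}A^3\Big).\]
These results use the fact that the graph can be built while it is explored, so that the number of active vertices or half-edges is close to a random walk.

Much less is known when the graph is arbitrary. Define the typical size of the largest component by
\[M=\min\big\{k\ge0:\P(\Cmax\ge k)\le e^{-1}\big\}.\]
Hutchcroft \cite{H1} proved that on every graph
\begin{equation}\label{tight}
\P(\Cmax\ge AM)\le e^{-A/9}\qquad\text{for all }A\ge1.
\end{equation}
Subcritical graphs show that the power of $A$ in \eqref{tight} cannot be raised in general. Our aim is to find what property of a graph is responsible for a cubic, or lighter, tail. We show that integrability of the two-point function $\tau(x,y)=\P(x\con y)$ is enough. For $q\ge1$ set
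\[K_q=n\bigg(\frac1{n^2}\sum_{x,y\in\Lambda}\tau(x,y)^q\bigg)^{1/(2q)}.\]
This is increasing in $q$, and $K_1^2$ is the expected sum of the squared component sizes. In the critical Erd\H{o}s--R\'enyi graph, $K_q\asymp n^{2/3}$ exactly when $q\le3/2$.

The following theorem is our main result. It assumes no symmetry, no bound on the degrees and no form of criticality.

\begin{thm}\label{mainthm}
There is a universal constant $C$ with the following property. Let $q\ge3/2$ and $K=K_q$. Then for all $s>0$,
\begin{equation}\label{volume}
\P(|\CC(V_n)|\ge s)\le \frac{CqK}{n}\Big(\frac Ks\Big)^{1/(2q-1)},
\end{equation}
and for all $A\ge1$,
\begin{equation}\label{tails}
\P(\Cmax\ge CqAK)\le e^{-A^{2q}}\quad\text{and}\quad \P(|\CC(V_n)|\ge CqAK)\le\frac{CqK}{n}\,e^{-A^{2q}}.
\end{equation}
\end{thm}

The proof allows some other choices of $K$. We call $K$ \emph{admissible} for $q\ge3/2$ if either
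\begin{equation}\label{adm}
\sum_{x,y\in\Lambda}\tau(x,y)^{3/2}\ind_{\{\tau(x,y)\ge t\}}\le K^{2q}n^{2-2q}\,t^{3/2-q}\qquad\text{for all }t>0,
\end{equation}
or $q=3/2$, $\Lambda=V$ and $K^3=n^2\nabla$, where
\[\nabla=\max_x\sum_{y,z}\tau(x,y)\tau(y,z)\tau(z,x)\]
is the triangle diagram. Condition \eqref{adm} is a weak-$L^q$ bound, and $K_q$ satisfies it. We prove Theorem \ref{mainthm} for every admissible $K$.

Both the exponent and the range of $q$ are best possible.

\begin{thm}\label{optthm}
For $q\ge1$, let $\beta(q)$ be the supremum of those $\beta$ for which there is a constant $C$ such that $\P(\Cmax\ge CAK_q)\le e^{-A^\beta}$ for all graphs, all edge probabilities and all $A\ge1$. Then
\[\beta(q)=2\quad\text{for }1\le q<3/2,\qquad\text{and}\qquad\beta(q)=2q\quad\text{for }q\ge3/2.\]
\end{thm}

In the critical windows that are understood, the two-point function is flat, in the sense that $K_q$ and $K_1$ are comparable for some $q\ge3/2$. Our next result says that flatness alone determines the typical size and makes \eqref{tight} superexponential.

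\begin{thm}\label{flatthm}
There are universal constants $c,C>0$ such that if $K$ is admissible for $q\ge3/2$ and $K\le LK_1$ for some $L\ge1$, then
\[cL^{-4}K\le M\le 3K_1\qquad\text{and}\qquad\P(\Cmax\ge CqL^4AM)\le e^{-A^{2q}}\quad\text{for all }A\ge1.\]
\end{thm}

Theorems \ref{mainthm} and \ref{flatthm} rest on a lower bound for the three-point function $\tau(x,y,z)=\P(x\con y\con z)$. The tree-graph inequality of Aizenman and Newman \cite{AN} states that
\begin{equation}\label{tree}
\tau(a_1,a_2,a_3)\le\sum_{x\in V}\tau(a_1,x)\tau(a_2,x)\tau(a_3,x).
\end{equation}
It has the following converse.

\begin{thm}\label{revthm}
For any $a_1,a_2,a_3\in V$ and $\nu:V\to[0,\infty)$, define
\begin{align*}
J&=\sum_x\nu(x)\,\tau(a_1,x)\tau(a_2,x)\tau(a_3,x),\\
D&=\sum_{x,y}\nu(x)\nu(y)\,\tau(x,y)\sum_{(i,j,k)}\tau(a_i,x)\tau(a_j,y)\tau(a_k,x,y),
\end{align*}
where $(i,j,k)$ runs over the six orderings of $(1,2,3)$. Then $J^2\le10^9\,\tau(a_1,a_2,a_3)\,D$.
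\end{thm}

On $\Z^d$ these results have the following consequence. Write $\langle z\rangle=\max\{1,\|z\|_\infty\}$.

\begin{cor}\label{latticecor}
Consider Bernoulli bond percolation on $\Z^d$, either nearest-neighbour or long-range. Suppose that $\tau(x,y)\asymp\phi(\langle x-y\rangle)^2$, where $\phi$ is positive and non-increasing, and that for some $0<\rho<d/3$ we have $\phi(R)\ge c(r/R)^\rho\phi(r)$ whenever $1\le r\le R$. Then
\begin{equation}\label{threept}
\tau(x,y,z)\asymp\sqrt{\tau(x,y)\tau(y,z)\tau(z,x)}\qquad\text{uniformly in }x,y,z.
\end{equation}
Moreover, for $\Lambda=[-r,r]^d\cap\Z^d$ we have $M\asymp r^d\phi(r)$ and $\P(\Cmax\ge CAM)\le\exp(-A^{d/\rho})$ for all $A\ge1$, with constants that do not depend on $r$.
\end{cor}

Guo, Li and Zeng \cite[Theorem 1.1]{GLZ} verify these hypotheses for critical percolation on $\Z^3$, with $\phi$ the one-arm probability. (Their proof uses an estimate from an announced companion paper.) Their theorem therefore gives \eqref{threept} in three dimensions.

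\subsection{Related work}

Superexponential tails were previously obtained model by model. Besides \cite{Pi,NP,DR2}, see \cite{DR1} for the near-critical Erd\H{o}s--R\'enyi graph, and Kiss \cite{Ki} for the planar lattice, where the input is control of arm probabilities. As noted in \cite{GLZ}, Kiss's hypotheses also hold on $\Z^3$. Borgs, Chayes, Kesten and Spencer \cite{BCKS} derived hyperscaling from assumptions on crossing probabilities. Our hypotheses involve only the two-point function.

Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{BCHSS} studied finite transitive graphs under a triangle condition, which they verified for the hypercube and for tori of high dimension. For those graphs Theorem \ref{mainthm} gives a cubic tail on the scale $n^{2/3}$; this also follows from their volume bound and Lemma \ref{splitlem} below. Hutchcroft \cite{H2} quantified the dependence of critical behaviour on $\nabla$ for infinite transitive graphs. Here $\nabla$ may be large and the graph need not be transitive.

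Gladkov \cite{Gl} proved the upper bound in \eqref{threept} on every graph. The matching lower bound is expected at criticality on $\Z^d$ exactly when $d<6$. It was known for the triangular lattice, and Hutchcroft proved related results for long-range models; see the discussion in \cite{BH}.

Our proof borrows three tools. Gladkov's combination of depth-first search with a decision-tree BK inequality is the basis of Proposition \ref{upperprop}. A lemma of Feng \cite{Fe} compares attaching to an open path with hitting it in an independent configuration. Finally, cutting a large component into disjoint witnesses is the idea behind \eqref{tight}. The second-moment argument in Section \ref{revsec} is similar in spirit to the work of Lyons, Peres and Schramm \cite{LPS} on intersections with loop-erased walks.

One motivation for \cite{DR2} was dynamical percolation. Roberts and \c{S}eng\"ul \cite{RS} showed that the critical dynamical Erd\H{o}s--R\'enyi graph has components of order $n^{2/3}(\log n)^{1/3}$ at exceptional times; see \cite{FKR} for recent progress. Remark \ref{dynrem} extends their upper bound to all graphs.

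\subsection{Open problems}

Theorem \ref{optthm} shows that our exponents are optimal over the class of all graphs. We do not prove a matching lower bound for the tail on a given graph, and we do not recover sharp constants such as those of \cite{Pi,DR2}.

We also do not know whether flatness holds in the critical window of the torus in dimensions four and five. In dimension six we expect it to fail by a power of the logarithm. One would like to know whether, on every finite transitive graph, the weaker hypothesis $M\ge cK_1$ already implies a cubic tail on the scale $M$.

\subsection{Graph-theoretic terminology and general notation}

We write $x\con y$ if an open path, possibly of length zero, joins $x$ to $y$. For a set $B$ of vertices, $\tau(x,B)$ is the probability that $x\con b$ for some $b\in B$. A \emph{witness} for an increasing event is a set of open edges whose being open forces the event. We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants. Numbered constants $C_1,C_2,\dots$ are universal and fixed, while $c$ and $C$ may change between occurrences.

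\subsection{Inequalities from the literature}

We use the inequalities of Harris \cite{Ha} and of van den Berg and Kesten (BK) \cite{BK}, together with \eqref{tree}. Gladkov's inequality \cite[Theorem 6.2]{Gl} states that on every graph
\begin{equation}\label{gladkov}
\tau(x,y,z)^2\le8\,\tau(x,y)\tau(y,z)\tau(z,x);
\end{equation}
this is trivial if two of the vertices coincide. The rooted form of \eqref{tight}, also from \cite[Theorem 2.2]{H1}, is
\begin{equation}\label{rooted}
\P(|\CC(x)|\ge AM)\le e^{1-A/9}\,\P(|\CC(x)|\ge M)\qquad\text{for all }x\in V\text{ and }A\ge1.
\end{equation}
Feng's lemma is stated as Lemma \ref{fenglem}.

\subsection{Structure of the paper}

Section \ref{explsec} describes a depth-first exploration and its basic properties. Section \ref{mainsec} deduces Theorems \ref{mainthm} and \ref{flatthm} from Theorem \ref{revthm}, which is proved in Section \ref{revsec}. Section \ref{exsec} contains the proofs of Theorem \ref{optthm} and Corollary \ref{latticecor}.

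\section{The exploration process}\label{explsec}

Fix a source $o\in V$ and a non-empty target $B\subseteq V\setminus\{o\}$. Following \cite{Fe,GLZ}, we pass to a graph $\widehat G$ of maximal degree three. Replace each vertex $x$ by a path $I_x$ of always-open edges, and attach the edges incident to $x$ at distinct vertices of $I_x$. At further distinct vertices attach leaves by always-open edges: a \emph{test leaf} $x^*$ to every $I_x$, a \emph{source leaf} $o_*$ to $I_o$, and a \emph{terminal leaf} to $I_b$ for each $b\in B$. Let $B_*$ be the set of terminal leaves. Connections between leaves of $\widehat G$ are the same as connections between the corresponding vertices of $G$.

At each vertex of $\widehat G$, order the incident edges uniformly at random, independently of everything else. During the exploration each vertex is \emph{unseen}, \emph{active} or \emph{explored}, and the active vertices form an open path starting at $o_*$. Initially $o_*$ is active and all other vertices are unseen. At step $t\ge1$, let $v$ be the last vertex of the active path.
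\begin{itemize}
\item[(a)] If $v$ has an untested edge, we test the first such edge. If it is open and its other endpoint is unseen, that endpoint is appended to the active path.
\item[(b)] If $v$ has no untested edge, it is removed from the active path and declared explored.
\item[(c)] We stop with \emph{success} when a terminal leaf becomes active, and with \emph{failure} when no active vertex remains.
\end{itemize}
Let $T$ be the last step, $\U_t$ the set of unseen vertices after step $t$, and $\F_t$ the $\sigma$-algebra generated by the orderings and the first $t$ steps. Given $\F_t$, the untested edges are independent and have their original laws. On success, let $\Gamma=(v_0,\dots,v_\ell)$ be the final active path, and set
\[S=\{x\in V:I_x\cap\Gamma\ne\emptyset\}.\]

We need two properties. All edges at an explored vertex have been tested, and a tested open edge has no unseen endpoint. Hence:
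\begin{itemize}
\item[(E1)] An open path that starts in $\U_t$ and leaves $\U_t$ first does so at an active vertex, and uses only untested edges up to that point.
\end{itemize}
Suppose that the active path is $(v_0,\dots,v_i)$. Call an edge $v_iw$ \emph{viable} if it is open and $w$ is joined to $B_*$ by an open path avoiding $v_0,\dots,v_i$. By (E1), such a $w$ is unseen, and once it becomes active it cannot become explored before the search succeeds. Hence:
\begin{itemize}
\item[(E2)] The search succeeds if and only if $o\con B$. In that case $\Gamma$ leaves each $v_i$ along the first viable edge in the ordering at $v_i$.
\end{itemize}

\subsection{Relating the exploration process to connection probabilities}

By (E2), given the open edges, each step of $\Gamma$ is uniform among the viable edges. This is the random path in the following result. We use the form stated in \cite[Lemma 2.1]{GLZ}.

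\begin{lem}[Feng \cite{Fe}]\label{fenglem}
On success, for every $x\in V$,
\[\P(o\con x\mid\Gamma)\ge1-\big(1-\tau(x,S)\big)^{1/3}\ge\tfrac13\,\tau(x,S).\]
\end{lem}

Here and below, $\tau(x,S)$ is the function $\tau(x,\cdot)$ evaluated at the random set $S$. It is the probability of reaching $S$ in an independent configuration.

On success, for $x\in V$ and $0\le i\le j\le\ell$, write $x\to[i,j]$ for the event that $x^*$ is joined to one of $v_i,\dots,v_j$ by an open path of edges that are untested at time $T$. Define
\[X_{[i,j]}(x)=\P\big(x\to[i,j]\,\big|\,\F_T\big)\qquad\text{and}\qquad X(x)=X_{[0,\ell]}(x).\]
On failure set $X(x)=0$.

\begin{lem}\label{comparelem}
On success, for every $x\in V$,
\[X(x)\le\tau(x,S)\qquad\text{and}\qquad\E[X(x)\mid\Gamma]\ge\tfrac12\,\P(o\con x\mid\Gamma)\ge\tfrac16\,\tau(x,S).\]
\end{lem}

\begin{proof}
The first bound holds because the untested edges have their original laws. The last is Lemma \ref{fenglem}.

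For the middle bound, condition on $\Gamma$ and on a configuration in which $o\con x$. Let $\mathcal D$ be the open component of $x^*$ after the edges of $\Gamma$ are removed, and let $v_j$ be the last vertex of $\Gamma$ in $\mathcal D$. Each vertex of $\Gamma$ has at most one edge outside $\Gamma$, which we call its side edge. So $\mathcal D\setminus\Gamma$ is connected, and the only open edges leaving it are the side edges of the vertices of $\mathcal D\cap\Gamma$.

If $v_i\in\mathcal D$ and $i<j$, then the side edge of $v_i$ is viable, so by (E2) it comes after $v_iv_{i+1}$ in the ordering at $v_i$. Also by (E2), our conditioning constrains the orderings at different vertices separately. The ordering at $v_j$ is either unconstrained, or constrained to put $v_jv_{j+1}$ before the side edge. Thus $v_jv_{j+1}$ comes before the side edge with conditional probability at least $1/2$. When it does, the search never enters $\mathcal D\setminus\Gamma$ and tests none of the edges of $\mathcal D$, so that $x\to[0,\ell]$.
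\end{proof}

\subsection{Proof ideas}

The product $\tau(a_1,x)\tau(a_2,x)\tau(a_3,x)$ is the probability of three arms from $x$ in three independent configurations. To prove Theorem \ref{revthm} we merge these arms into one tree. We first show that two arms can be exchanged for a path $\Gamma$ from $a_1$ to $a_2$, weighted by $X(x)^2$. A second exploration, from $a_3$ to $S$, treats the third arm in the same way, and Lemma \ref{fenglem} turns its success into a real connection. Many vertices $x$ can give the same tree. We control this multiplicity by a second moment, which produces the term $D$.

Theorem \ref{revthm} bounds the third moment of the component sizes from below in terms of the second. Since it holds on every graph, we may apply it after deleting the components of a random set of vertices. This gives a differential inequality, which integrates to \eqref{volume}. The tail bounds then follow by cutting a large component into many pieces of a suitable size.

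\begin{center}\textbf{Notation summary}\end{center}
\begin{enumerate}
\item $\widehat G$ is the auxiliary graph, with test leaves $x^*$, source leaf $o_*$ and terminal leaves $B_*$;
\item $\U_t$ is the unseen set and $\F_t$ the information available after step $t$;
\item $\Gamma=(v_0,\dots,v_\ell)$ is the final active path and $S$ its projection to $G$;
\item $X(x)$ is the conditional probability that $x^*$ is joined to $\Gamma$ by untested edges.
\end{enumerate}

\section{Proof of Theorems \ref{mainthm} and \ref{flatthm}}\label{mainsec}

Throughout this section $K$ is admissible for $q\ge3/2$, and
\[\alpha=\frac{2q-1}{2q-2}\in(1,2].\]
Taking $t=1$ in \eqref{adm}, or using $\nabla\ge1$, we see that
\begin{equation}\label{Klower}
K^{2q}\ge n^{2q-1}.
\end{equation}
For an induced subgraph $H$ of $G$, let $m_j(H)$ be the expected sum of the $j$th powers of the component sizes for percolation on $H$. Thus $m_2(G)=K_1^2$. The following consequence of Theorem \ref{revthm} is proved in Section \ref{momentsec}.

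\begin{prop}\label{momentprop}
There is a universal constant $C_2\ge1$ such that, for every induced subgraph $H$,
\[\frac{m_3(H)}{K^3}\ge\frac1{C_2}\Big(\frac{m_2(H)}{K^2}\Big)^{1+\alpha}.\]
\end{prop}

Let $N_s=\sum_{x\in\Lambda}\P(|\CC(x)|\ge s)$. We also need an elementary lemma, proved in Section \ref{splitsec}.

\begin{lem}\label{splitlem}
For all integers $s,j\ge1$ and all $x\in V$,
\[\P(\Cmax\ge2js)\le\Big(\frac{eN_s}{js}\Big)^j\quad\text{and}\quad\P(|\CC(x)|\ge3s)\le\P(|\CC(x)|\ge s)\,\P(\Cmax\ge s).\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{mainthm}]
For $h\ge0$ let $g_j(h)=\E\sum_{\CC}|\CC|^je^{-h|\CC|}$, where the sum is over the components in $G$. Then $g_2'=-g_3$. As in the ghost-field method of \cite{AB}, mark each vertex of $\Lambda$ independently with probability $1-e^{-h}$. Let $H$ be the subgraph induced by the union of the components that contain no mark. Given $H$, the edges inside $H$ still have their original product law, so $g_j(h)=\E[m_j(H)]$.

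Set $f(u)=K^{-2}g_2(u/K)$. By Proposition \ref{momentprop} and Jensen's inequality,
\[-f'(u)=K^{-3}g_3(u/K)\ge f(u)^{1+\alpha}/C_2.\]
Therefore $(f^{-\alpha})'\ge1/C_2$, and so $f(u)\le C_2u^{-1/\alpha}$. Since $1-1/\alpha=1/(2q-1)$, we obtain
\[(1-e^{-1})N_s\le\E\sum_{\CC}|\CC|\big(1-e^{-|\CC|/s}\big)=K\int_0^{K/s}f(u)\,\mathrm du\le(2q-1)C_2K\Big(\frac Ks\Big)^{1/(2q-1)}.\]
With $C_3=4C_2$ this gives
\begin{equation}\label{Ns}
N_s\le C_3qK(K/s)^{1/(2q-1)},
\end{equation}
which is \eqref{volume}.

Now let $C_4=4e^2C_3$, $k=C_4qAK$ and $\sigma=KA^{1-2q}$. If $\sigma<1$, then \eqref{Klower} gives $(AK)^{2q-1}>K^{2q}\ge n^{2q-1}$, so that $k>n$ and $\P(\Cmax\ge k)=0$. Otherwise put $s=\lceil\sigma\rceil\le2\sigma$ and $j=\lfloor k/(2s)\rfloor$. As $k/(2s)\ge2A^{2q}$, we have $j\ge A^{2q}$ and $js\ge k/4$. By \eqref{Ns},
\[N_s\le C_3qAK=\frac{k}{4e^2}\le\frac{js}{e^2}.\]
Lemma \ref{splitlem} now gives
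\begin{equation}\label{maxbound}
\P(\Cmax\ge C_4qAK)\le e^{-j}\le e^{-A^{2q}}.
\end{equation}

Finally, apply the second part of Lemma \ref{splitlem} with $s=\lceil k\rceil\le2k$ and average over $x\in\Lambda$. Since $s\ge K$, \eqref{Ns} and \eqref{maxbound} show that
\[\P(|\CC(V_n)|\ge6k)\le\frac{C_3qK}{n}\,e^{-A^{2q}}.\]
The theorem follows with $C=6C_4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flatthm}]
Markov's inequality gives $\P(\Cmax\ge k)\le K_1^2/k^2$. Since $K_1\ge1$, this implies $M\le3K_1$. By \eqref{rooted},
\[\E\big[|\CC(x)|^2\big]\le M\,\E|\CC(x)|+CM^2\,\P(|\CC(x)|\ge M)\le(C+1)M\,\E|\CC(x)|.\]
Summing over $x\in\Lambda$ gives $m_3(G)\le(C+1)Mm_2(G)$. On the other hand, Proposition \ref{momentprop} yields
\[\frac{m_3(G)}{m_2(G)}\ge\frac K{C_2}\Big(\frac{K_1}{K}\Big)^{2\alpha}\ge\frac{K}{C_2L^4}.\]
Hence $M\ge cL^{-4}K$, and the tail bound follows from \eqref{maxbound}.
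\end{proof}

\begin{oss}\label{dynrem}
Suppose that each edge is resampled at rate one, starting from stationarity. The expected number of times that the process leaves an event $\mathcal A$ during $[0,1]$ is at most $|E|\,\P(\mathcal A)$. So $\mathcal A$ occurs at some time in $[0,1]$ with probability at most $(1+|E|)\P(\mathcal A)$. By \eqref{maxbound}, with probability at least $1-1/(1+|E|)$, all components at all these times have size at most $CqK(\log(2+|E|))^{1/(2q)}$.
\end{oss}

\subsection{From two points to three: proof of Proposition \ref{momentprop}}\label{momentsec}

In this proof all connection probabilities refer to $H$, all sums are over $\Lambda\cap H$, and $m_j=m_j(H)$. We may assume that $\Lambda\cap H\neq\emptyset$. Connection probabilities in $H$ are at most those in $G$, so \eqref{adm} and the bound $\nabla$ on the triangle diagram remain valid, with the same values of $n$ and $K$. Set
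\[\chi(x)=\sum_z\tau(x,z)\ge1\qquad\text{and}\qquad\kappa(x,y)=\sum_z\tau(x,y,z),\]
so that $\sum_x\chi(x)=m_2$ and $\sum_{x,y}\kappa(x,y)=m_3$.

Let $\mu\ge0$ be a function on $\Lambda\cap H$, and apply Theorem \ref{revthm} with $\nu=\mu/\chi$. Take square roots, sum over $a_1,a_2,a_3$ and use the Cauchy--Schwarz inequality. With $C_1=6\cdot10^9$, the result is
\begin{equation}\label{summed}
\Big(\sum_x\mu(x)\chi(x)^2\Big)^2\le C_1m_3\sum_{x,y}\mu(x)\mu(y)\,\tau(x,y)\,\kappa(x,y).
\end{equation}

Suppose first that \eqref{adm} holds. Let $\theta=m_2/(2n)$ and $\mu=\chi^{-1/2}\ind_{\{\chi\ge\theta\}}$. The vertices with $\chi(x)<\theta$ contribute at most $m_2/2$ to $\sum_x\chi(x)$. So the left-hand side of \eqref{summed} is at least $\theta m_2^2/4=m_2^3/(8n)$.

By \eqref{gladkov} and the Cauchy--Schwarz inequality, $\kappa(x,y)\le\sqrt{8\tau(x,y)\chi(x)\chi(y)}$. We use this for the pairs with $\tau(x,y)\ge t$, and we use $\mu(x)\mu(y)\le1/\theta$ for the other pairs. This gives, for every $t>0$,
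\[\frac{m_2^3}{8n}\le C_1m_3\Big(3K^{2q}n^{2-2q}t^{3/2-q}+\frac{2tnm_3}{m_2}\Big).\]
Choose $t=m_2^4/(32C_1n^2m_3^2)$, so that the second term on the right is half of the left-hand side. Rearranging, we find
\[m_2^{4q-3}\le(48C_1)^{q-1/2}K^{2q}m_3^{2q-2},\]
that is, $(m_2/K^2)^{1+\alpha}\le(48C_1)^{\alpha/2}\,m_3/K^3$. Since $\alpha\le2$, the proposition holds with $C_2=48C_1$.

Suppose instead that $q=3/2$, $\Lambda=V$ and $K^3=n^2\nabla$. Take $\mu=1$. The left-hand side of \eqref{summed} is at least $m_2^4/n^2$. By \eqref{tree}, the double sum on the right is at most
\[\sum_{w,x,y}\chi(w)\,\tau(w,x)\tau(x,y)\tau(y,w)\le\nabla m_2.\]
Thus $m_2^3\le C_1K^3m_3$, which is the claim for $\alpha=2$.\qed

\subsection{Cutting a large component into pieces: proof of Lemma \ref{splitlem}}\label{splitsec}

Consider a rooted tree with a set $W$ of at least $s$ distinguished vertices. We claim that the tree is a union of two edge-disjoint subtrees $\mathsf T_1$ and $\mathsf T'$, the second containing the root, and that $W$ can be partitioned into $W_1\subseteq\mathsf T_1$ and $W'\subseteq\mathsf T'$ with $s\le|W_1|\le2s$.

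To see this, take a deepest vertex $v$ with at least $s$ distinguished descendants, counting $v$ itself. These descendants fall into groups, namely $\{v\}\cap W$ and one group for each child of $v$. Each group has at most $s$ elements. Add groups to $W_1$ one at a time until $|W_1|\ge s$. Let $\mathsf T_1$ consist of $v$ and the branches used, and let $\mathsf T'$ consist of $v$ and the rest of the tree.

If $|\CC(x)|\ge3s$, apply the claim to an open spanning tree of $\CC(x)$ rooted at $x$, with $W=\Lambda\cap\CC(x)$. We get disjoint witnesses for $\{|\CC(x)|\ge s\}$ and $\{\Cmax\ge s\}$. The BK inequality gives the second bound.

If $\Cmax\ge2js$, then $j$ applications of the claim produce edge-disjoint open trees $\mathsf T_1,\dots,\mathsf T_j$ and disjoint sets $W_i\subseteq\mathsf T_i\cap\Lambda$, each with at least $s$ elements. So there are at least $j!\,s^j$ sequences $(x_1,\dots,x_j)\in\Lambda^j$ for which the events $\{|\CC(x_i)|\ge s\}$ occur disjointly. By the BK inequality, the expected number of such sequences is at most $N_s^j$. The first bound follows from Markov's inequality and $j!\ge(j/e)^j$.\qed

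\section{Proof of Theorem \ref{revthm}}\label{revsec}

We need lower and upper bounds on the moments of $X$. Both concern the exploration from a source $o$ to a target $B$, and they are proved in Sections \ref{lowersec} and \ref{uppersec} respectively.

\begin{prop}\label{lowerprop}
For every $x\in V$,
\begin{equation}\label{low1}
\tau(o,x)\,\tau(x,B)\le12\,\E[X(x)^2]+\tau(x,B)\,\E[X(x)].
\end{equation}
If $B=\{b\}$, then
\begin{equation}\label{low2}
\tau(o,x)\,\tau(x,b)\le18\,\E[X(x)^2].
\end{equation}
\end{prop}

\begin{prop}\label{upperprop}
For all $x,y\in V$,
\begin{align}
\E[X(x)X(y)]&\le\tau(o,x,y),\label{up1}\\
\E[X(x)^2X(y)^2]&\le256\,\tau(x,y)\big(\tau(o,x)\tau(y,B)+\tau(o,y)\tau(x,B)\big).\label{up2}
\end{align}
If $B=\{b\}$, then
\begin{equation}\label{up3}
\E[X(x)X(y)^2]\le8\big(\tau(o,x,y)\tau(y,b)+\tau(o,y)\tau(x,y,b)\big).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{revthm}]
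Attach a new vertex to each $a_i$ by an always-open edge, replace $a_i$ by that vertex, and set $\nu=0$ there. This changes none of the quantities in the theorem. So we may assume that $a_1,a_2,a_3$ are distinct and have degree one.

Run the exploration from $a_1$ to $\{a_2\}$, obtaining $S$ and $X$. On success $a_3\notin S$, because $a_3$ has degree one. In that case run a second exploration, from $a_3$ to $S$, using an independent configuration and independent orderings. Write $Y$ for the function that plays the role of $X$ in the second exploration, and $\E'$ for expectation given the first exploration. Let $\Omega$ be the event that both explorations succeed. By Lemma \ref{fenglem},
\begin{equation}\label{Omega}
\P(\Omega)=\E\big[\ind_{\{a_1\con a_2\}}\,\tau(a_3,S)\big]\le3\,\tau(a_1,a_2,a_3).
\end{equation}

On $\Omega$, define
\[Z_1=\sum_x\nu(x)X(x)^2Y(x)\qquad\text{and}\qquad Z_2=\sum_x\nu(x)\frac{X(x)^2Y(x)^2}{\tau(x,S)},\]
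and set $Z_1=Z_2=0$ off $\Omega$. Since $X(x)\le\tau(x,S)$, we may omit every $x$ with $\tau(x,S)=0$. Applied to the second exploration, \eqref{low1} says that
\[\tau(a_3,x)\le\E'[Y(x)]+\frac{12\,\E'[Y(x)^2]}{\tau(x,S)}.\]
Multiply by $\nu(x)X(x)^2$, sum over $x$ and take expectations. Using \eqref{low2} for the first exploration, we obtain
\begin{equation}\label{firstmoment}
\frac J{18}\le\sum_x\nu(x)\,\tau(a_3,x)\,\E[X(x)^2]\le\E[Z_1]+12\,\E[Z_2].
\end{equation}

We turn to the second moments. By \eqref{up1} for $Y$ and \eqref{up2} for $X$,
\[\E[Z_1^2]\le\sum_{x,y}\nu(x)\nu(y)\,\tau(a_3,x,y)\,\E[X(x)^2X(y)^2]\le256D.\]
For $Z_2$ we first use \eqref{up2} for $Y$, which gives
\[\E'[Y(x)^2Y(y)^2]\le256\,\tau(x,y)\big(\tau(a_3,x)\tau(y,S)+\tau(a_3,y)\tau(x,S)\big).\]
By symmetry, the two terms on the right contribute equally to the sum over $x$ and $y$. Using $X(x)\le\tau(x,S)$ and then \eqref{up3} for $X$, we get
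\begin{align*}
\E[Z_2^2]&\le512\sum_{x,y}\nu(x)\nu(y)\,\tau(x,y)\,\tau(a_3,x)\,\E\big[X(x)X(y)^2\big]\\
&\le4096\sum_{x,y}\nu(x)\nu(y)\,\tau(x,y)\,\tau(a_3,x)\big(\tau(a_1,x,y)\tau(a_2,y)+\tau(a_1,y)\tau(a_2,x,y)\big)\\
&\le4096D.
\end{align*}
Both variables vanish off $\Omega$, so $\E[Z_i]^2\le\P(\Omega)\,\E[Z_i^2]$. Combining this with \eqref{Omega} and \eqref{firstmoment},
\[J\le18\,(16+12\cdot64)\sqrt{3\,\tau(a_1,a_2,a_3)\,D}.\]
Since $3\,(18\cdot784)^2<10^9$, the theorem follows.
\end{proof}

\subsection{Merging two independent arms: proof of Proposition \ref{lowerprop}}\label{lowersec}

Freeze the exploration after time $T$, which is bounded. Let
\[Q_t=\P(o\con x\mid\F_t).\]
This is a martingale with $Q_0=\tau(o,x)$. Let $R_t$ be the probability that, in an independent configuration, $x^*$ is joined to $B_*$ by an open path with all its vertices in $\U_t$. The process $R_t$ is adapted and non-increasing. Since $o_*$ is a leaf, $R_0=\tau(x,B)$. We have
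\[Q_tR_t-Q_{t-1}R_{t-1}=(Q_t-Q_{t-1})R_{t-1}-Q_t(R_{t-1}-R_t),\]
and the first term on the right has mean zero. Summing over $t$,
\begin{equation}\label{parts}
\tau(o,x)\,\tau(x,B)=\E[Q_TR_T]+\E\sum_{t\ge1}Q_t(R_{t-1}-R_t).
\end{equation}

If $x^*\notin\U_T$, then $R_T=0$. If $x^*\in\U_T$, then (E1) shows that $Q_T=X(x)$, whether or not the search succeeds. Hence
\begin{equation}\label{term1}
\E[Q_TR_T]\le\tau(x,B)\,\E[X(x)].
\end{equation}

For the other term, let $\mathcal B_t$ be the event that, in the configuration being explored, $x^*$ is joined to $B_*$ inside $\U_{t-1}$ but not inside $\U_t$. These events are disjoint. Edges with both endpoints in $\U_{t-1}$ are still untested after step $t$, so
\[\P(\mathcal B_t\mid\F_t)=R_{t-1}-R_t.\]
The last term of \eqref{parts} therefore equals $\E\sum_tQ_t\ind_{\mathcal B_t}$.

On $\mathcal B_t$, a vertex $w$ becomes active at step $t$, and $w$ lies on an open path in $\U_{t-1}$ from $x^*$ to $B_*$. Thus $o\con x$, and the edge along which $w$ was reached is viable. By (E2), the search succeeds and the active path at time $t$ is an initial segment of $\Gamma$. Moreover $x^*$ is not explored at time $t$. By (E1), $Q_t$ is then at most the probability that $x^*$ is joined to the active path in an independent configuration. So $Q_t\le\tau(x,S)$ on $\mathcal B_t$.

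Write $\overline X=\E[X(x)\mid\Gamma]$ on success and $\overline X=0$ on failure. By Lemma \ref{comparelem} and Jensen's inequality,
\[\E\sum_tQ_t\ind_{\mathcal B_t}\le\E\big[\ind_{\{o\con B\}}\,\P(o\con x\mid\Gamma)\,\tau(x,S)\big]\le12\,\E\big[\overline X^2\big]\le12\,\E[X(x)^2].\]
Together with \eqref{parts} and \eqref{term1}, this proves \eqref{low1}.

If $B=\{b\}$, then on success $b\in S$, so that $\tau(x,b)\le\tau(x,S)\le6\overline X$. Hence $\tau(x,b)\,\E[X(x)]\le6\,\E[X(x)^2]$, and \eqref{low2} follows.\qed

\subsection{Separating the arms again: proof of Proposition \ref{upperprop}}\label{uppersec}

We use the following decision-tree form of the BK inequality. It is due to Gladkov \cite{Gl} in the case of two events, and we include the short proof.

\begin{lem}\label{bklem}
Run an adaptive procedure that tests edges one at a time and then stops. Let $\omega^1,\dots,\omega^m$ be configurations that agree with the outcomes on the tested edges, and are sampled independently of each other on the remaining edges. Let $\mathcal A_1,\dots,\mathcal A_m$ be increasing events. Let $\mathcal W$ be the event that each $\mathcal A_i$ has a witness in $\omega^i$, with no tested edge belonging to two of these witnesses. Then $\P(\mathcal W)\le\prod_i\P(\mathcal A_i)$.
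\end{lem}

\begin{proof}
By conditioning on any auxiliary randomness, we may assume that the procedure is a deterministic decision tree. Choose a node at which an edge $e$ is tested and after which the procedure stops, whatever the outcome. Modify the procedure so that it stops at this node without testing $e$. We claim that $\P(\mathcal W)$ does not decrease.

Condition on reaching the node and on the states of all edges other than $e$ in all $m$ configurations. These have the same law under both procedures. If the witnesses can be chosen to avoid $e$, then $\mathcal W$ holds in both cases. Otherwise the original procedure gives $\mathcal W$ conditional probability $0$ or $p_e$. In the second case $e$ is used by just one witness, say the $i$th. Under the modified procedure $\mathcal W$ then holds whenever $e$ is open in $\omega^i$, which has probability $p_e$.

Repeating this step, we reach the procedure that tests nothing. For that procedure the configurations are independent, and the bound is an equality.
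\end{proof}

Given $\F_T$, the events $\{z\to[i,j]\}$ are increasing in the untested edges. By Harris's inequality,
\begin{equation}\label{harris}
X_{[i,j]}(x)\,X_{[i,j]}(y)\le\P\big(x\to[i,j],\ y\to[i,j]\,\big|\,\F_T\big).
\end{equation}
Taking $[i,j]=[0,\ell]$ and averaging proves \eqref{up1}.

For the other two bounds we may restrict to the event that $X(x),X(y)>0$. Note that $X_{[i,j]}(z)$ is increasing and subadditive in the interval $[i,j]$. For $z\in\{x,y\}$, let $i(z)$ be the smallest $i$ such that $X_{[0,i]}(z)\ge X(z)/2$. By subadditivity we also have $X_{[i(z),\ell]}(z)\ge X(z)/2$.

To prove \eqref{up3}, put $i=i(y)$. At least one of $X_{[0,i]}(x)$ and $X_{[i,\ell]}(x)$ is at least $X(x)/2$. In the first case, \eqref{harris} gives
\[X(x)X(y)^2\le8\,\P\big(x\to[0,i],\ y\to[0,i]\,\big|\,\F_T\big)\,\P\big(y\to[i,\ell]\,\big|\,\F_T\big).\]
The product on the right is the conditional probability that the first event occurs in $\omega^1$ and the second in $\omega^2$, where $\omega^1,\omega^2$ are as in Lemma \ref{bklem}. When this happens, $\{o\con x\con y\}$ has a witness in $\omega^1$ whose only tested edges are those of $\Gamma$ before $v_i$. Similarly $\{y\con b\}$ has a witness in $\omega^2$ whose only tested edges are those of $\Gamma$ after $v_i$. By Lemma \ref{bklem}, this case contributes at most $8\,\tau(o,x,y)\tau(y,b)$ to the expectation. In the same way, the other case contributes at most $8\,\tau(o,y)\tau(x,y,b)$.

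To prove \eqref{up2}, suppose first that $i=i(x)\le i(y)$. Then $X_{[0,i]}(x)\ge X(x)/2$ and $X_{[i,\ell]}(y)\ge X(y)/2$. Let $j$ be the smallest index with $X_{[0,j]}(x)\ge X(x)/4$, and let $k$ be the largest index with $X_{[k,\ell]}(y)\ge X(y)/4$. Then $j\le i\le k$, and subadditivity gives
\[X_{[j,k]}(x)\ge X_{[j,i]}(x)\ge X(x)/4\qquad\text{and}\qquad X_{[j,k]}(y)\ge X_{[i,k]}(y)\ge X(y)/4.\]
Therefore, by \eqref{harris},
\[X(x)^2X(y)^2\le256\,X_{[0,j]}(x)\;\P\big(x\to[j,k],\ y\to[j,k]\,\big|\,\F_T\big)\;X_{[k,\ell]}(y).\]
We realise the three factors in three configurations $\omega^1,\omega^2,\omega^3$. They provide witnesses for $\{o\con x\}$, $\{x\con y\}$ and $\{y\con B\}$, whose tested edges lie in three edge-disjoint segments of $\Gamma$. By Lemma \ref{bklem}, this case contributes at most $256\,\tau(o,x)\tau(x,y)\tau(y,B)$. Exchanging $x$ and $y$ handles the case $i(y)<i(x)$ and completes the proof.\qed

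\section{Proof of Theorem \ref{optthm} and Corollary \ref{latticecor}}\label{exsec}

\subsection{The exponents are optimal: proof of Theorem \ref{optthm}}

Theorem \ref{mainthm} gives $\beta(q)\ge2q$ for $q\ge3/2$. By Markov's inequality $N_s\le K_1^2/s$, and clearly $K_1^2\ge n$. So \eqref{Klower} and \eqref{Ns} hold with $q=1$ and $K=K_1$. The proof of \eqref{maxbound} used nothing else, and therefore
\[\P(\Cmax\ge C_4AK_1)\le e^{-A^2}.\]
As $K_q\ge K_1$, we conclude that $\beta(q)\ge2$ for every $q\ge1$.

For the upper bounds we take $\Lambda=V$. First let $G$ be a path on $n$ vertices, with $p_e=1/2$. Then $\sum_{x,y}\tau(x,y)^q\le3n$, so $A=n/K_q$ satisfies $A^{2q}\ge n/3$. Thus
\[\P(\Cmax\ge AK_q)\ge2^{-n}\ge8^{-A^{2q}}.\]
Letting $n\to\infty$ shows that $\beta(q)\le2q$.

Now let $1\le q<3/2$. Fix a large constant $B$, and consider the Erd\H{o}s--R\'enyi graph with $p=(1-\varepsilon)/n$, where $\varepsilon=Bn^{-1/3}/3$. Counting paths gives $\tau(x,y)\le1/(\varepsilon n)$ for $x\ne y$, so
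\[K_q^{2q}\le n^{2q-1}+(3/B)^qn^{4q/3}.\]
Since $2q-1<4q/3$, we have $K_q\le2B^{-1/2}n^{2/3}$ for large $n$. By \cite[Theorem 1.1]{DR1}, if $B$ is large, $|\lambda|\le B/3$ and $p=(1+\lambda n^{-1/3})/n$, then for large $n$
\[\P(\Cmax>Bn^{2/3})\asymp B^{-3/2}\exp\Big(-\frac{B^3}8+\frac{\lambda B^2}2-\frac{\lambda^2B}2\Big).\]
For $\lambda=-B/3$ the probability is at least $e^{-B^3}$. Taking $A=B^{3/2}/2$, we obtain $\P(\Cmax\ge AK_q)\ge e^{-4A^2}$. Since $A$ can be arbitrarily large, $\beta(q)\le2$.\qed

\subsection{Percolation on $\Z^d$: proof of Corollary \ref{latticecor}}

Connection probabilities on a countable graph are increasing limits of those on finite subgraphs, and \eqref{adm} is inherited by subgraphs. So \eqref{gladkov}, Theorem \ref{mainthm} and Proposition \ref{momentprop} extend to $\Z^d$ for finite $\Lambda$, as does Theorem \ref{revthm} for finitely supported $\nu$. Since \eqref{rooted} holds on countable graphs, Theorem \ref{flatthm} extends too. In this proof, constants may depend on $d$, $\rho$ and the constants in the hypotheses.

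Let $\Lambda=[-r,r]^d\cap\Z^d$ and $q=d/(2\rho)>3/2$. For $x,y\in\Lambda$ we have $\tau(x,y)\le\gamma\langle x-y\rangle^{-2\rho}$, where $\gamma=C\phi(r)^2r^{2\rho}$. As $3\rho<d$,
\[\sum_{x,y\in\Lambda}\tau(x,y)^{3/2}\ind_{\{\tau(x,y)\ge t\}}\le n\gamma^{3/2}\sum_{\langle z\rangle^{2\rho}\le\gamma/t}\langle z\rangle^{-3\rho}\le Cn\gamma^qt^{3/2-q}\le Cn^2\phi(r)^{2q}t^{3/2-q}.\]
Thus $K=Cn\phi(r)$ is admissible. Summing the two-point bounds gives $K_1\asymp n\phi(r)$. The statements about $M$ and $\Cmax$ now follow from Theorem \ref{flatthm}.

The upper bound in \eqref{threept} is \eqref{gladkov}. For the lower bound, label the three points $a_1,a_2,a_3$ so that $r=\langle a_1-a_2\rangle$ is the smallest of the three distances. Put $R=\langle a_1-a_3\rangle$, so that $\langle a_2-a_3\rangle\asymp R$. Let $e_1$ be the first unit vector. At least one of the two boxes $a_1\pm5re_1+[-r,r]^d$ is at distance at least $4r$ from $a_3$; call it $\Delta$. Every point of $\Delta$ is at distance of order $r$ from $a_1$ and $a_2$, and of order $R$ from $a_3$.

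Apply Theorem \ref{revthm} with $\nu=\ind_\Delta$. Then $J\ge cr^d\phi(r)^4\phi(R)^2$. Bounding each factor $\tau(a_k,x,y)$ by \eqref{gladkov}, we also have
\[D\le C\phi(r)^4\phi(R)^2\sum_{x,y\in\Delta}\tau(x,y)^{3/2}\le Cr^{2d}\phi(r)^7\phi(R)^2,\]
where the last step again uses $3\rho<d$. Hence
\[\tau(a_1,a_2,a_3)\ge c\,\phi(r)\phi(R)^2\ge c\sqrt{\tau(a_1,a_2)\tau(a_2,a_3)\tau(a_3,a_1)},\]
as required.\qed

\end{document}
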